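\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Existence and Uniqueness of Complete Spacelike Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a spacelike mean curvature flow in $\R^{n,m}$ which is complete at positive times is determined by its initial value. This holds in every dimension and codimension, with no assumption on curvature or growth. The possible initial values are exactly the entire $1$-Lipschitz graphs containing no null line. We give applications to pseudo-hyperbolic space and to the K\"ahler--Ricci flow on tube domains.
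\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Definition and backgrounds}

The spacelike mean curvature flow moves an $n$-dimensional spacelike submanifold of the pseudo-Euclidean space $\R^{n,m}$ with normal velocity equal to its mean curvature vector $H$. Here $\R^{n,m}=\R^n\times\R^m$ carries the form $\ip{(x,y)}{(x,y)}=|x|^2-|y|^2$, and spacelike means that the induced metric $g$ is positive definite. If such a submanifold is connected and complete, its projection to $\R^n$ is a covering map, because it does not decrease lengths. The submanifold is therefore a graph over all of $\R^n$. Writing $M_t$ for the image of $F(t,x)=(x,u(t,x))$, the flow becomes the system
\begin{equation}\label{e:flow}
\p_tu=g^{ij}\p_i\p_ju,\qquad g_{ij}=\delta_{ij}-\p_iu\cdot\p_ju>0 .
\end{equation}
We call a smooth solution on $(0,T)\times\R^n$ a \emph{complete flow} if $g(t)$ is complete for each $t\in(0,T)$. No uniformity in $x$ or $t$ is required.

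In codimension one, flows of this kind are used to construct spacelike slices in general relativity \cite{EH91}. When $m=n$, the Lagrangian solutions are given by the equation $\p_t\varphi=\log\det D^2\varphi$ \cite{Hua11}, which is a symmetry reduction of the K\"ahler--Ricci flow. When $n=m=3$, the system is a reduction of the $G_2$-Laplacian flow \cite{LL21}.

Existence is known in great generality. Ecker \cite{Eck97} proved that every smooth entire spacelike graph in Minkowski space is the initial value of a solution of \eqref{e:flow} for all time. Lambert and Lotay \cite{LL21} extended this to every codimension; see \cite{LS11} for compact graphs. These theorems assume nothing at infinity, and they do not include uniqueness. In fact uniqueness fails without a further condition. The translating curve
\begin{equation}\label{e:translator}
u(t,x)=t+\log\cosh x
\end{equation}
solves \eqref{e:flow} in $\R^{1,1}$, and we shall see that it is not the only solution with its initial value. Note that it has finite length. The problem is to find a condition which selects exactly one solution for general data.

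For the Ricci flow on surfaces the right condition is completeness at positive times. This was shown by Giesen and Topping \cite{GT11,Top15} for smooth data, and by Topping and Yin \cite{TY24} for nonatomic measures. The case $n=m=1$ of \eqref{e:flow} reduces to a logarithmic diffusion equation and is related to those results. In higher dimensions, the uniqueness theorems for noncompact Ricci flows \cite{Che09,Lee25} and for Euclidean mean curvature flows \cite{CY07,LM17} all involve curvature hypotheses. To our knowledge, the corresponding question for \eqref{e:flow} has remained open for $n\ge2$, even for complete smooth data in Minkowski space.

A related idea was developed for a different equation. To prove uniqueness for the skew mean curvature flow, Song \cite{Son21} joined the Gauss maps of two solutions by a geodesic in the Grassmannian, and identified their tangent spaces by parallel transport along it. (For Schr\"odinger maps, a comparison by parallel transport appears earlier in \cite{McG07}.) This identification uses no distance in the ambient space. It is therefore well suited to $\R^{n,m}$, which has no invariant norm. We show that it turns the timelike separation of two flows into a subsolution of a heat equation.

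\subsection{Main results}

By an \emph{entire graph} we mean the graph of a $1$-Lipschitz map $\R^n\to\R^m$. Convergence of entire graphs means locally uniform convergence of the maps. A flow has \emph{initial value} $M_0$ if $M_t\to M_0$ as $t\to0$. A \emph{null line} is a full affine line whose direction $\xi\neq0$ satisfies $\ip\xi\xi=0$. We write $A$ for the second fundamental form, and $\norm\cdot$ for the positive norm on tensors defined by $\ip\cdot\cdot$ on the tangent bundle and by $-\ip\cdot\cdot$ on the normal bundle.

\begin{thm}\label{t:main}
Let $n,m\ge1$ and let $M_0\subset\R^{n,m}$ be an entire graph. A complete flow with initial value $M_0$ exists if and only if $M_0$ contains no null line. In that case it is unique, it extends to all $t>0$, and
\begin{equation}\label{e:bounds}
\norm A^2\le\frac m{2t},\qquad \norm{\n^kA}^2\le\frac{C(n,m,k)}{t^{k+1}}\quad(k\ge1).
\end{equation}
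Moreover, every complete flow has an initial value. If a sequence of entire graphs without null lines converges to $M_0$, and $M_0$ has no null line, then the flows converge in $C^\infty_{loc}((0,\infty)\times\R^n)$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item The initial graph may be incomplete or nonsmooth, and it may contain null segments and null rays. For example, the future light cone in $\R^{n,1}$ evolves into the hyperboloids of radius $\sqrt{2nt}$.
\item The curve \eqref{e:translator} is incomplete, so it differs from the flow that the theorem assigns to $\log\cosh x$. Thus completeness cannot be dropped.
\item The constant $m/2$ is attained by a product of $m$ expanding hyperbolas in $\R^{m,m}$. The same bound appears in \cite{LL21} under additional hypotheses on the solution.
\end{enumerate}
\end{rem}

Existence is proved in Section~\ref{s:existence}. Uniqueness follows from a stronger statement, proved in Section~\ref{s:uniqueness}. For points $p,q$ and entire graphs $M,\tilde M$ put
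\[
\ell(p,q)=\max\{-\ip{p-q}{p-q},0\}^{1/2},\qquad
\delta(M,\tilde M)=\sup_{p\in M,\ q\in\tilde M}\ell(p,q).
\]
We will see that $\delta$ is a metric with values in $[0,\infty]$, and that it dominates $\sup|u-\tilde u|$.

\begin{thm}\label{t:contraction}
Any two complete flows on $(0,T)$ satisfy
\[
\delta(M_t,\tilde M_t)\le\delta(M_s,\tilde M_s),\qquad 0\le s\le t<T .
\]
\end{thm}

Three consequences are derived in Section~\ref{s:applications}. The first concerns self-expanders, that is, submanifolds $E$ for which $\sqrt t\,E$ is a flow. Convergence to a self-expander was obtained in \cite{LL21} for data asymptotic to a uniformly spacelike cone.

\begin{cor}\label{c:expander}
Complete self-expanders $E$ correspond bijectively to the entire graphs $\mathcal C$ that are cones with vertex $0$ and contain no null line, by $\mathcal C=\lim_{t\to0}\sqrt t\,E$. If $M_t$ is a complete flow on $(0,\infty)$ and $\lambda^{-1}M_0\to\mathcal C$ as $\lambda\to\infty$, then $t^{-1/2}M_t\to E$ locally smoothly as $t\to\infty$.
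\end{cor}

The second concerns the pseudo-hyperbolic space $\HH^{n,m-1}=\{p:\ip pp=-1\}$, which is anti-de Sitter space when $m=2$. Its complete maximal submanifolds were classified by Seppi, Smith and Toulisse \cite{SST23}. We show that they attract every complete flow.

\begin{cor}\label{c:pseudo}
Let $N_0\subset\HH^{n,m-1}$ be a connected complete spacelike $n$-dimensional submanifold. There is a unique mean curvature flow $N_\tau$ in $\HH^{n,m-1}$ which starts from $N_0$ and is complete for $\tau>0$. It exists for all $\tau>0$ and converges locally smoothly to a complete maximal submanifold $N_\infty$, with
\[
\delta(N_\tau,N_\infty)\le2e^{-n\tau}.
\]
\end{cor}

For the third, let $\Omega\subset\R^n$ be open and convex. A Hessian metric $h=D^2\varphi$ on $\Omega$ defines a K\"ahler metric on the tube $\Omega+i\R^n$, which is complete exactly when $h$ is. Up to a constant factor in time, the K\"ahler--Ricci flow of such metrics is
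\begin{equation}\label{e:KRF}
\p_th=D^2\log\det h .
\end{equation}

\begin{cor}\label{c:KRF}
Let $\varphi_0:\Omega\to\R$ be any convex function. There is a smooth solution of \eqref{e:KRF} by complete Hessian metrics, with $h(t)\to D^2\varphi_0$ in distributions as $t\to0$, if and only if $\varphi_0$ is not affine on any full line contained in $\Omega$. The solution is then unique and exists for all $t>0$.
\end{cor}

This extends the theory of \cite{Top15,TY24} to all complex dimensions, within the class of Hessian metrics. If $\varphi_0=0$ and $\Omega$ contains no line, uniqueness and scaling give $h(t)=t\,h(1)$, which recovers the K\"ahler--Einstein metric of Cheng and Yau \cite{CY82}.

\subsection{Further problems}

We leave the following questions open.
\begin{enumerate}
\item Is a complete K\"ahler--Ricci flow determined by its initial metric when there is no symmetry?
\item For which curved ambient spaces does Theorem~\ref{t:contraction} have an analogue?
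\item Which initial graphs also admit an incomplete solution of \eqref{e:flow}?
\end{enumerate}

\section{Existence of complete flows}\label{s:existence}

\subsection{Idea of proof}

We approximate $M_0$ by periodic graphs and pass to the limit in their flows. Two estimates make this possible, and both hold for every complete flow. The first is $\norm A^2\le m/2t$. It comes from the fact that the induced metrics form a supersolution of the Ricci flow, so that Chen's localization argument \cite{Che09} applies. The second is $\delta(M_t,M_s)\le\sqrt{2n(t-s)}$.

It remains to keep the tangent planes away from the light cone. If they degenerate while the curvature stays bounded, the limit contains a whole null line; a similar alternative for maximal submanifolds appears in \cite{BS10,SST23}. The second estimate then forces a null line in $M_0$.

Throughout, $|\cdot|$ is the Euclidean norm, and $|Du|$ is the operator norm.

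\subsection{Geometry of entire graphs}

\begin{lem}\label{l:graphs}
\begin{enumerate}
\item An entire graph meets every negative definite affine $m$-plane in exactly one point.
\item The function $\delta$ is a metric with values in $[0,\infty]$. It dominates $\sup|u-\tilde u|$ and is lower semicontinuous under convergence of graphs.
\item An entire graph contained in a hyperplane $\{\ip\cdot\xi=c\}$, with $\xi$ null, is a union of lines parallel to $\xi$.
\item If $M$ contains a null line with direction $\xi$ and $\delta(M,\tilde M)<\infty$, then $\tilde M$ lies in such a hyperplane. In particular $\tilde M$ contains a null line.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The plane has the form $\{x=a+By\}$ with $|B|<1$. The equation $y=u(a+By)$ has a unique solution by the contraction principle.

(2) We have $\delta(M,M)=0$ because $u$ is $1$-Lipschitz. Comparing points over the same $x$ gives $\delta\ge\sup|u-\tilde u|$. Lower semicontinuity holds because $\delta$ is a supremum of continuous functions of the values of $u$ and $\tilde u$.

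For the triangle inequality, take $p\in M$ and $q\in\tilde M$ with $\ell(p,q)>0$, and let $M'$ be a third entire graph. Choose a negative definite affine $m$-plane through $p$ and $q$. It meets $M'$ at a point $p'$. On this plane $\ell$ is a Euclidean distance, so
\[
\ell(p,q)\le\ell(p,p')+\ell(p',q)\le\delta(M,M')+\delta(M',\tilde M).
\]

(3) Normalize $\xi=(a,b)$ so that $|a|=|b|=1$. Then $b\cdot(u(x+\sigma a)-u(x))=\sigma$, while $|u(x+\sigma a)-u(x)|\le|\sigma|$. Hence $u(x+\sigma a)=u(x)+\sigma b$.

(4) Let the line be $p+\R\xi$ and let $q\in\tilde M$. The function
\[
\sigma\mapsto\ip{p+\sigma\xi-q}{p+\sigma\xi-q}=\ip{p-q}{p-q}+2\sigma\ip{p-q}\xi
\]
is bounded below on $\R$. So $\ip q\xi=\ip p\xi$.
\end{proof}

On a smooth spacelike graph, let $\Lambda(p)$ be the largest Euclidean length of a unit tangent vector at $p$. Tangent vectors have the form $(a,Du\,a)$ and normal vectors have the form $(Du^Tb,b)$. Hence
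\[
\Lambda^2=\frac{1+|Du|^2}{1-|Du|^2},
\]
and $\Lambda$ is also the largest Euclidean length of a unit normal vector.

\begin{lem}\label{l:Lambda}
Let $M$ be a smooth spacelike entire graph with $\norm A\le K$. Along any unit speed curve $c$ in $M$,
\[
\Lambda(c(\sigma))\le e^{K|\sigma|}\Lambda(c(0)),\qquad |c(\sigma)-c(0)|\le|\sigma|e^{K|\sigma|}\Lambda(c(0)).
\]
In particular $M$ is complete.
\end{lem}

\begin{proof}
A parallel unit tangent field $e$ along $c$ satisfies $e'=A(c',e)$, so $|e'|\le K\Lambda$. Since $\Lambda$ is the maximum of $|e|$ over all such fields, Gronwall's inequality gives the first bound. The second follows from $|c'|\le\Lambda$. Thus curves of finite length stay in compact subsets of the closed set $M$.
\end{proof}

\subsection{Evolution equations}

Let $D_t$ be the time derivative along normal trajectories, which always exist locally. Since $D_tF=H=\Delta F$, the heat operator of the flow is
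\[
\Box=D_t-\Delta=\p_t-g^{ij}\p_i\p_j ,
\]
and $\Box F=0$. We recall the standard evolution equations; see \cite{LL21}. In an orthonormal tangent frame, and with $R^\perp$ the normal curvature,
\begin{align}
D_tg&=-2\ip HA,\label{e:g}\\
\Box\norm A^2&=-2\norm{\n A}^2-2\sum_{i,j,k,l}\ip{A_{ij}}{A_{kl}}^2-2\norm{R^\perp}^2\le-\frac2m\norm A^4,\label{e:A}\\
(\n_t-\Delta)\n^kA&=\sum_{i+j+l=k}\n^iA*\n^jA*\n^lA .\label{e:dA}
\end{align}
Here $*$ denotes a linear combination of contractions. The inequality in \eqref{e:A} is the Cauchy--Schwarz inequality for an $m\times m$ matrix with trace $\norm A^2$.

The Gauss equation reads $\Ric(X,X)=\ip H{A(X,X)}+\sum_k\norm{A(X,e_k)}^2$. Together with \eqref{e:g} it gives
\begin{equation}\label{e:super}
\tfrac12D_tg+\Ric\ge0 .
\end{equation}

\subsection{A priori estimates}

Fix a complete flow and an interval $[s,S]\subset(0,T)$. Constants in this subsection may depend on both. Let $r(t,x)$ be the $g(t)$-distance from $0$ to $x$ in $\R^n$.

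An \emph{upper support} for a function $b$ at $(t_0,x_0)$ is a smooth function $\hat b$, defined near that point, which equals $b$ at the point and satisfies $\hat b\ge b$ for $t\le t_0$. The next lemma adapts \cite[Lemma 8.3]{Per02}.

\begin{lem}\label{l:distance}
The function $r$ is continuous and proper on $[s,S]\times\R^n$. There is a constant $C$ such that, at every point with $t_0>s$ and $r\ge1$, the function $r$ has an upper support $\hat r$ satisfying $\norm{\n\hat r}=1$ and $\Box\hat r\ge-C$ at that point.
\end{lem}

\begin{proof}
Closed $g(t_0)$-balls are compact, and on each of them $g(t)\to g(t_0)$ uniformly as $t\to t_0$. Hence for $t$ near $t_0$ the set $\{r(t,\cdot)\le R\}$ lies in the $g(t_0)$-ball of radius $2R$, and $r(t,\cdot)\to r(t_0,\cdot)$ uniformly on compact sets. This proves the first claim.

Let $\gamma:[0,l]\to\R^n$ be a minimizing unit speed $g(t_0)$-geodesic from $0$ to $x_0$, where $l\ge1$. Near $\gamma$, and for $t$ near $t_0$, identify the time slices by normal trajectories. After this identification the base point $x=0$ moves, with speed less than a constant $C_1$ that is uniform on $[s,S]$.

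Let $\chi(\sigma)=\min\{\sigma,1\}$. For a small tangent vector $v$ at $x_0$, let $V$ be its parallel extension along $\gamma$ and put $\gamma_v=\exp_\gamma(\chi V)$, using the metric $g(t_0)$. Then
\[
\hat r(t,\exp_{x_0}v)=\operatorname{Length}_{g(t)}(\gamma_v)+C_1(t_0-t)
\]
is an upper support for $r$. At $(t_0,x_0)$, the first and second variation formulas and \eqref{e:super} give $\norm{\n\hat r}=1$ and
\[
\Delta\hat r=n-1-\int_0^l\chi^2\Ric(\gamma',\gamma')\,d\sigma,\qquad
D_t\hat r\ge-\int_0^l\Ric(\gamma',\gamma')\,d\sigma-C_1 .
\]
Therefore
\[
\Box\hat r\ge-(n-1)-C_1-\int_0^1(1-\chi^2)\Ric(\gamma',\gamma')\,d\sigma .
\]
The last integral only involves the compact set $\{r\le1\}$, so it is uniformly bounded.
\end{proof}

\begin{prop}\label{p:curvature}
Every complete flow satisfies $\norm A^2\le m/2t$.
\end{prop}

\begin{proof}
Choose a smooth nonincreasing $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$, $\zeta=0$ on $[2,\infty)$, and $\zeta'^2\le C\zeta$. For $R\ge1$ put $\eta=\zeta(r/R)$ and $Z=(t-s)\eta\norm A^2$. By Lemma~\ref{l:distance}, $Z$ attains its maximum on $[s,S]\times\R^n$. Suppose that the maximum is positive, so that it occurs at a time $t_0>s$.

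If $r<1$ at the maximum point, then $\eta=1$ nearby. Otherwise we replace $r$ by $\hat r$. This does not increase $Z$ for $t\le t_0$, so the point is still a maximum among nearby points with $t\le t_0$. In both cases, at that point,
\[
\Box\eta\le C/R,\qquad \norm{\n\eta}^2\le C\eta/R^2,\qquad \n Z=0,\qquad\Box Z\ge0 .
\]
Using \eqref{e:A} and $\n\norm A^2=-\norm A^2\n\eta/\eta$, we obtain
\[
0\le\eta\norm A^2+(t_0-s)\Big(-\frac2m\eta\norm A^4+\frac CR\norm A^2\Big).
\]
Hence $\frac2m\max Z\le1+C(S-s)/R$. Let $R\to\infty$, and then let $s\to0$.
\end{proof}

By Proposition~\ref{p:curvature} and Lemma~\ref{l:Lambda}, the position vector grows at most exponentially:
\begin{equation}\label{e:growth}
|F|\le Ce^{Cr}\quad\text{on }[s,S]\times\R^n .
\end{equation}
This is slow enough for the maximum principle.

\begin{lem}\label{l:barrier}
For every $\kappa>0$ there is a continuous function $b\ge e^{\kappa r}$ on $[s,S]\times\R^n$ which has, at each point with $t>s$, an upper support satisfying $\Box\hat b>0$ at that point. Consequently, if $f$ is smooth with $\Box f\le0$ and $f\le Ce^{Cr}$, then
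\[
\sup f(t,\cdot)\le\sup f(s,\cdot),\qquad s\le t\le S .
\]
\end{lem}

\begin{proof}
Choose a smooth nondecreasing function $\psi(r)\ge e^{\kappa r}$ on $[0,\infty)$ which is constant on $[0,1]$ and equals $e^{\kappa r}$ for large $r$. Then $\psi'+|\psi''|\le C\psi$. Where $r\ge1$, Lemma~\ref{l:distance} gives $\Box\psi(\hat r)=\psi'\Box\hat r-\psi''\ge-C\psi$. So $b=e^{\beta t}\psi(r)$ has the required properties when $\beta$ is large.

For the second claim, take $\kappa$ larger than the growth rate of $f$. For $\varepsilon>0$ the function $f-\varepsilon b$ attains its maximum. If this happened at a time $t_0>s$, then $\Box(f-\varepsilon\hat b)\ge0$ at the maximum point, which is impossible. Hence $f\le\sup f(s,\cdot)+\varepsilon b$. Let $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{p:displacement}
Every complete flow has an initial value $M_0$, which contains no null line, and
\begin{equation}\label{e:displacement}
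\delta(M_t,M_s)\le\sqrt{2n(t-s)},\qquad0\le s\le t<T .
\end{equation}
\end{prop}

\begin{proof}
Let $s>0$ and $p\in M_s$. Since $\Box F=0$, the function
\[
f=-\ip{F-p}{F-p}-2n(t-s)
\]
satisfies $\Box f=0$. It is nonpositive at time $s$. By \eqref{e:growth} and Lemma~\ref{l:barrier} it stays nonpositive, which is \eqref{e:displacement} for $s>0$.

By Lemma~\ref{l:graphs}(2), $u(t,\cdot)$ converges uniformly as $t\to0$, and \eqref{e:displacement} extends to $s=0$. A spacelike submanifold contains no null line. By Lemma~\ref{l:graphs}(4), neither does $M_0$.
\end{proof}

\subsection{Proof of existence}

We use the following elementary fact twice. If $\Lambda$ and all $\norm{\n^kA}$ are bounded on some set, then so are all spatial derivatives of $u$ of positive order. Indeed, write $A_{ij}=(A_{ij}^x,A_{ij}^y)\in\R^n\times\R^m$. The identity $\p_i\p_jF=A_{ij}+\Gamma_{ij}^k\p_kF$ gives
\[
\Gamma_{ij}=-A_{ij}^x,\qquad \p_i\p_ju=A^y_{ij}-Du\,A^x_{ij},
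\]
and one differentiates these formulas inductively. Time derivatives are then controlled by \eqref{e:flow}.

\begin{lem}\label{l:periodic}
If $u_0$ is smooth and periodic with $|Du_0|<1$, then it is the initial value of a complete flow on $(0,\infty)$ satisfying \eqref{e:bounds}.
\end{lem}

\begin{proof}
This is a standard compact case; compare \cite{LS11}. On the torus, \eqref{e:flow} is a strictly parabolic system, so it has a periodic solution on a maximal interval $[0,T)$. Periodic metrics are complete, so $\norm A^2\le m/2t$. The usual Bernstein argument on $[t/2,t]$, based on \eqref{e:dA} and the maximum principle on the torus, gives the rest of \eqref{e:bounds}.

Along a normal trajectory, a unit tangent field $e$ whose time derivative is normal satisfies $D_te=\n_e^\perp H$. As in Lemma~\ref{l:Lambda}, $\Lambda$ therefore grows at most by the factor $\exp\int\norm{\n H}\,dt$. If $T<\infty$, it follows that $\Lambda$ is bounded on $[T/2,T)$, and hence so are all derivatives of $u$. The solution then extends past $T$, a contradiction.
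\end{proof}

\begin{prop}\label{p:compactness}
Let $M^k_t$ be complete flows on $(0,\infty)$ satisfying \eqref{e:bounds}. Suppose that $M_0^k\to M_0$ and that $M_0$ contains no null line. Then a subsequence converges in $C^\infty_{loc}((0,\infty)\times\R^n)$ to a complete flow with initial value $M_0$, which also satisfies \eqref{e:bounds}.
\end{prop}

\begin{proof}
The maps $u^k$ are $1$-Lipschitz in $x$, and uniformly $\frac12$-H\"older in $t$ by \eqref{e:displacement}. So a subsequence converges locally uniformly on $[0,\infty)\times\R^n$. The limit is a family of entire graphs $M_t$ with $\delta(M_t,M_0)\le\sqrt{2nt}$. By Lemma~\ref{l:graphs}(4), no $M_t$ contains a null line.

We claim that $\Lambda$ is bounded on compact subsets of $(0,\infty)\times\R^n$, uniformly in $k$. If not, then along a subsequence there are times $t_k\to t>0$, points $p_k\in M^k_{t_k}$ with $p_k\to p$, and unit tangent vectors $e_k$ at $p_k$ with
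\[
|e_k|=\Lambda(p_k)=:\Lambda_k\to\infty .
\]
We may assume that $e_k/\Lambda_k\to\xi$. Then $|\xi|=1$ and $\ip\xi\xi=0$.

Let $c_k:\R\to M^k_{t_k}$ be the geodesic with $c_k'(0)=e_k$. The second fundamental forms of the $M^k_{t_k}$ are bounded by one constant $K$. Since $c_k''=A(c_k',c_k')$, Lemma~\ref{l:Lambda} gives $|c_k''(\sigma)|\le K\Lambda_ke^{K|\sigma|}$. Thus for every fixed $\sigma\in\R$,
\[
\Big|c_k\Big(\frac\sigma{\Lambda_k}\Big)-p_k-\sigma\frac{e_k}{\Lambda_k}\Big|\le\frac{K\sigma^2}{\Lambda_k}e^{K|\sigma|/\Lambda_k}\longrightarrow0 .
\]
So $M_t$ contains the null line $p+\R\xi$. This contradiction proves the claim.

The claim and \eqref{e:bounds} give local uniform bounds on all derivatives of $u^k$. The limit is therefore a smooth spacelike solution of \eqref{e:flow} satisfying \eqref{e:bounds}. It is complete by Lemma~\ref{l:Lambda}.
\end{proof}

\begin{thm}\label{t:existence}
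Every entire graph $M_0$ without a null line is the initial value of a complete flow on $(0,\infty)$ satisfying \eqref{e:bounds}.
\end{thm}

\begin{proof}
Let $\pi_k:\R^n\to[-k,k]^n$ be the periodic map which equals the identity on the cube and is extended by reflection in its faces. It is $1$-Lipschitz. Let $u_0^k$ be a mollification of $(1-1/k)\,u_0\circ\pi_k$ at scale $1/k$. These maps are smooth and periodic, they satisfy $|Du_0^k|\le1-1/k$, and they converge locally uniformly to $u_0$. Apply Lemma~\ref{l:periodic} and Proposition~\ref{p:compactness}.
\end{proof}

\section{Uniqueness of complete flows}\label{s:uniqueness}

\subsection{Idea of proof}

Subtracting the equations for two solutions $u$ and $\tilde u$ produces the term $(g^{ij}-\tilde g^{ij})\p_i\p_j\tilde u$. We have no control of this term at infinity, where the tangent planes may approach the light cone. We therefore consider the invariant quantity
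\begin{equation}\label{e:f}
f(t,x,\tilde x)=-\ip{F(t,x)-\tilde F(t,\tilde x)}{F(t,x)-\tilde F(t,\tilde x)} .
\end{equation}
Doubling the variables in this way is a familiar device for geometric flows \cite{And15}. For maximal submanifolds, maximum principles for the timelike separation are used in \cite{BS10,SST23}.

To obtain an equation for $f$, we must decide which direction on $\tilde M_t$ is paired with a given direction on $M_t$. We pair them by principal angles, which agrees with Song's parallel transport \cite{Son21}. In that paper the transport enters an $L^2$ energy, one term of which is the squared distance between the Gauss maps. Here the same squared distance appears as a dissipation term, and $f$ is a subsolution at every point. The estimates of Section~\ref{s:existence} then allow us to apply the maximum principle from any positive time. Finally, the triangle inequality for $\delta$ lets us pass to time zero, where the geometry may be arbitrarily bad.

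\subsection{Parallel transport on the Grassmannian}

Let $G=O(n,m)/(O(n)\times O(m))$ be the space of positive definite $n$-planes in $\R^{n,m}$. It is a symmetric space of noncompact type, so any two points are joined by a unique geodesic. Its tautological bundle has fiber $P$ over $P\in G$, and its connection is differentiation followed by orthogonal projection. For $P,\tilde P\in G$, let
\[
\PP:P\to\tilde P
\]
be parallel transport along the geodesic. In contrast with the compact Grassmannian in \cite{Son21}, the two planes need not be close. We normalize the distance $d_G$ as in the proof below.

\begin{lem}\label{l:transport}
The map $\PP$ is an isometry. For any orthonormal basis $e_1,\dots,e_n$ of $P$,
\[
\sum_{i=1}^n\ip{e_i-\PP e_i}{e_i-\PP e_i}\le-d_G(P,\tilde P)^2 .
\]
\end{lem}

\begin{proof}
The sum is a trace, so we may choose the basis. The plane $\tilde P$ is the graph of a linear map $P\to P^\perp$ of norm less than $1$. Write its singular values as $\tanh\theta_i$, with $\theta_i\ge0$. The singular value decomposition gives an orthonormal basis $e_i$ of $P$ and, for the indices with $\theta_i>0$, mutually orthogonal vectors $\nu_i\in P^\perp$ with $\ip{\nu_i}{\nu_i}=-1$, such that the map sends $e_i$ to $\tanh\theta_i\,\nu_i$. Put $\nu_i=0$ for the other indices, and let
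\[
e_i(\sigma)=\cosh(\sigma\theta_i)\,e_i+\sinh(\sigma\theta_i)\,\nu_i,\qquad0\le\sigma\le1 .
\]
These vectors are orthonormal. Their span $P_\sigma$ is the geodesic from $P$ to $\tilde P$, and $d_G(P,\tilde P)^2=\sum\theta_i^2$. Since $e_i'(\sigma)\perp P_\sigma$, they are parallel, so $\PP e_i=e_i(1)$. Finally,
\[
\ip{e_i-\PP e_i}{e_i-\PP e_i}=2-2\cosh\theta_i\le-\theta_i^2 .\qedhere
\]
\end{proof}

\subsection{The coupled heat operator}

Let $F$ and $\tilde F$ be two solutions of \eqref{e:flow}, with Gauss maps $\rho$ and $\tilde\rho$. At a point $(t,x,\tilde x)$, let $\PP$ be the transport from $\rho(t,x)$ to $\tilde\rho(t,\tilde x)$. Choose an orthonormal basis $e_i$ of $\rho(t,x)$, and define $E_i,\tilde E_i\in\R^n$ by
\[
dF(E_i)=e_i,\qquad d\tilde F(\tilde E_i)=\PP e_i .
\]
For a function $\phi$ of $(x,\tilde x)$, with Euclidean Hessian $D^2\phi$ on $\R^{2n}$, put
\[
L\phi=\sum_{i=1}^nD^2\phi\big((E_i,\tilde E_i),(E_i,\tilde E_i)\big).
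\]
This does not depend on the basis, and $L\phi\le0$ at a local maximum of $\phi$. Since $\PP$ is an isometry, we have $\sum E_i\otimes E_i=g^{-1}$ and $\sum\tilde E_i\otimes\tilde E_i=\tilde g^{-1}$. Hence
\begin{equation}\label{e:split}
(\p_t-L)\big(\phi(t,x)+\tilde\phi(t,\tilde x)\big)=\Box\phi+\tilde\Box\tilde\phi ,
\end{equation}
where $\tilde\Box$ is the heat operator of $\tilde F$.

\begin{lem}\label{l:subsolution}
The function \eqref{e:f} satisfies
\[
(\p_t-L)f\le-2\,d_G\big(\rho(t,x),\tilde\rho(t,\tilde x)\big)^2\le0 .
\]
\end{lem}

\begin{proof}
Put $Y=F(t,x)-\tilde F(t,\tilde x)$. By \eqref{e:split}, $(\p_t-L)Y=0$. The derivative of $Y$ in the direction $(E_i,\tilde E_i)$ is $e_i-\PP e_i$. Therefore
\[
(\p_t-L)f=-2\ip Y{(\p_t-L)Y}+2\sum_i\ip{e_i-\PP e_i}{e_i-\PP e_i},
\]
and Lemma~\ref{l:transport} applies.
\end{proof}

\subsection{Proof of uniqueness}

\begin{proof}[Proof of Theorem~\ref{t:contraction}]
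First let $0<s<S<T$, and assume that $\delta(M_s,\tilde M_s)<\infty$. By \eqref{e:growth},
\[
f\le C(e^{Cr}+e^{C\tilde r})\quad\text{on }[s,S]\times\R^{2n},
\]
where $r$ and $\tilde r$ are the distance functions of the two flows. Let $b$ and $\tilde b$ be the functions given by Lemma~\ref{l:barrier} for some $\kappa>C$. For $\varepsilon>0$, the function
\[
f(t,x,\tilde x)-\varepsilon b(t,x)-\varepsilon\tilde b(t,\tilde x)
\]
attains its maximum on $[s,S]\times\R^{2n}$.

Suppose that it does so at a time $t_0>s$. Replace $b$ and $\tilde b$ by their upper supports. The resulting smooth function still has a maximum at the same point, among nearby points with $t\le t_0$. So applying $\p_t-L$ to it gives a nonnegative value there. But this value is negative by Lemma~\ref{l:subsolution} and \eqref{e:split}.

The maximum is therefore attained at time $s$, and $f\le\delta(M_s,\tilde M_s)^2+\varepsilon(b+\tilde b)$. Letting $\varepsilon\to0$ proves the theorem for $s>0$.

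For $0<s\le t$, the triangle inequality and \eqref{e:displacement} now give
\[
\delta(M_t,\tilde M_t)\le\delta(M_s,\tilde M_s)\le\delta(M_0,\tilde M_0)+2\sqrt{2ns}.
\]
Let $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:displacement}, every complete flow has an initial value, and this contains no null line. Conversely, Theorem~\ref{t:existence} provides a flow for every such initial value. By Theorem~\ref{t:contraction}, any complete flow with the same initial value agrees with it. In particular every complete flow extends to $(0,\infty)$ and satisfies \eqref{e:bounds}. Continuous dependence follows by applying Proposition~\ref{p:compactness} to arbitrary subsequences, since the limit is unique.
\end{proof}

\section{Applications}\label{s:applications}

\subsection{Self-expanders and pseudo-hyperbolic space}

\begin{proof}[Proof of Corollary~\ref{c:expander}]
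If $M_t$ is the complete flow of $M_0$, then $\lambda^{-1}M_{\lambda^2t}$ is the complete flow of $\lambda^{-1}M_0$. By uniqueness, $M_0$ is a cone if and only if $M_t=\sqrt t\,M_1$ for all $t$. This gives the bijection. The convergence statement is continuous dependence, evaluated at time $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pseudo}]
Let $N$ be a spacelike $n$-dimensional submanifold of $\HH^{n,m-1}$. Its mean curvature vector in $\R^{n,m}$ is its mean curvature vector in $\HH^{n,m-1}$ plus $nF$. So $N_\tau$ is a flow in $\HH^{n,m-1}$ if and only if
\[
M_t=e^{n\tau}N_\tau,\qquad e^{2n\tau}=1+2nt,
\]
is a flow in $\R^{n,m}$. Uniqueness follows from Theorem~\ref{t:main}.

For existence, let $M_t$ be the complete flow of $N_0$ in $\R^{n,m}$. We must show that $w=\ip FF+1+2nt$ vanishes. Take $s>0$ with $\varepsilon=\sqrt{2ns}<1$. If $p\in M_s$ is timelike, choose a negative definite $m$-plane through $0$ and $p$. It meets $N_0$ at a point $q$ with $\ell(0,q)=1$ and $\ell(p,q)\le\varepsilon$. Hence $|\ell(0,p)-1|\le\varepsilon$.

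It follows that the timelike points form an open and closed subset of $M_s$. This subset contains the point over $x=0$, so it is all of $M_s$. Thus $|w|\le4\varepsilon$ at time $s$. Since $\Box w=0$, Lemma~\ref{l:barrier} gives the same bound at later times. Letting $s\to0$ gives $w=0$.

It remains to prove convergence. For $p,q\in N_0$ we have $\ip{p-q}{p-q}\ge0$, that is, $\ip pq\le-1$. Therefore
\[
\delta(\alpha N_0,\beta N_0)\le|\alpha-\beta|\qquad(\alpha,\beta>0).
\]
So $\alpha N_0$ converges as $\alpha\to0$ to a cone $\mathcal C$ with $\delta(\mathcal C,N_0)\le1$. By Lemma~\ref{l:graphs}(4), $\mathcal C$ contains no null line. Let $E$ be its self-expander. By Corollary~\ref{c:expander}, $N_\tau$ converges locally smoothly to $N_\infty=E/\sqrt{2n}$, which therefore lies in $\HH^{n,m-1}$.

The complete flow of $N_\infty$ in $\R^{n,m}$ is $\sqrt{1+2nt}\,N_\infty$. So $N_\infty$ is stationary in $\HH^{n,m-1}$, that is, maximal. It is also the flow of $\mathcal C$ at time $1/2n$, so $\delta(\mathcal C,N_\infty)\le1$ by \eqref{e:displacement}. Theorem~\ref{t:contraction} now gives
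\[
e^{n\tau}\delta(N_\tau,N_\infty)\le\delta(N_0,N_\infty)\le2 .\qedhere
\]
\end{proof}

\subsection{K\"ahler--Ricci flow on tube domains}

In this subsection we write $\R^{n,n}$ as $\R^n\times\R^n$ with the form $\ip{(x,y)}{(x,y)}=x\cdot y$. By Minty's theorem, the entire graphs are then exactly the maximal monotone subsets. The \emph{domain} of such a set is its projection to the first factor. We use the following standard facts \cite[Chapter 12]{RW98}.
\begin{itemize}
\item The domain of a maximal monotone set has convex closure, and it contains the interior of that closure.
\item If this interior is nonempty, the set is single-valued almost everywhere on it, and is determined by those values.
\item The subdifferential of a proper lower semicontinuous convex function is maximal monotone.
\end{itemize}
We also use Huang's theorem \cite{Hua11}. It states that if $\varphi_0\in C^2(\R^n)$ satisfies $\lambda I\le D^2\varphi_0\le\lambda'I$ with $\lambda>0$, then $\p_t\varphi=\log\det D^2\varphi$ has a solution for all $t>0$ which is smooth for $t>0$, is continuous up to $t=0$ with value $\varphi_0$, and obeys the same Hessian bounds.

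If $\p_t\varphi=\log\det D^2\varphi$, then $F=(x,D\varphi)$ has induced metric $h=D^2\varphi$ and satisfies $\p_tF=h^{ij}\p_i\p_jF$. So $F$ moves with normal velocity $H$.

\begin{proof}[Proof of Corollary~\ref{c:KRF}]
Extend $\varphi_0$ by $+\infty$ outside $\Omega$, take the lower semicontinuous envelope, and let $\Gamma$ be the graph of its subdifferential. The domain of $\Gamma$ lies between $\Omega$ and $\overline\Omega$.

\emph{Step 1: $\Gamma$ contains a null line if and only if $\varphi_0$ is affine on a full line in $\Omega$.}
Suppose that $\Gamma$ contains a null line with direction $(a,b)$, so that $a\cdot b=0$. By Lemma~\ref{l:graphs}, the function $b\cdot x+a\cdot y$ is constant on $\Gamma$, and $\Gamma$ is a union of lines parallel to $(a,b)$. Since $\Omega$ is open, $a\ne0$. For $(x,y)\in\Gamma$ with $x\in\Omega$, the line $x+\R a$ lies in $\overline\Omega$, hence in $\Omega$. Along it $\varphi_0$ has constant slope $a\cdot y$.

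Conversely, suppose that $\varphi_0$ has constant slope $c$ along $x+\R a\subset\Omega$. The subgradient inequality forces $a\cdot y=c$ at every point of $\Gamma$. Now apply Lemma~\ref{l:graphs}(3) with $\xi=(a,0)$.

\emph{Step 2: behavior at time zero.}
If $\delta(M,\tilde M)<\infty$, then the two domains have the same closure. Indeed, take $(x,y)\in M$ and $\lambda>0$. The negative definite plane $\{(x-a,y+\lambda a):a\in\R^n\}$ meets $\tilde M$ at a point with $\lambda|a|^2\le\delta(M,\tilde M)^2$. Let $\lambda\to\infty$.

Now suppose that a complete flow $M_t$ consists of graphs of maps $y(t,\cdot):\Omega\to\R^n$. Then the domain of $M_0$ has closure $\overline\Omega$, so it contains $\Omega$. By \eqref{e:displacement},
\[
(x-x')\cdot(y(t,x)-y')\ge-2nt\qquad\text{for all }(x',y')\in M_0 .
\]
Taking for $x'$ the vertices of a small simplex around $x$ shows that $y(t,\cdot)$ is locally bounded as $t\to0$. By maximality, every limit point of $(x,y(t,x))$ belongs to $M_0$. So $y(t,\cdot)$ converges in $L^1_{loc}(\Omega)$ to the map defined almost everywhere by $M_0$.

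\emph{Step 3: necessity and uniqueness.}
Let $h(t)=D^2\varphi(t)$ be a solution as in the statement, with $\varphi$ chosen smooth in $(t,x)$. By \eqref{e:KRF}, the function $\p_t\varphi-\log\det h$ is affine in $x$. After changing $\varphi$ by a time-dependent affine function, we may assume that it vanishes. The graphs of $D\varphi(t)$ then form a complete flow $M_t$.

By Step 2, the map defined by $M_0$ has distributional derivative $D^2\varphi_0$. Hence $M_0=\Gamma+(0,b)$ for a constant vector $b$. By Theorem~\ref{t:main}, $\Gamma$ contains no null line, and $M_t$ is the flow of $\Gamma$ translated by $(0,b)$. This determines $h(t)$.

\emph{Step 4: existence.}
Suppose that $\Gamma$ contains no null line, and let $M_t$ be its complete flow. For $t>0$, the tangent vectors of $M_t$ are spacelike, and so is the difference of any two distinct points of $M_t$. Thus the projection to the first factor is an injective local diffeomorphism. Its image is open and has closure $\overline\Omega$, so it equals $\Omega$. Hence $M_t$ is the graph of a smooth map $y(t,\cdot):\Omega\to\R^n$.

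We show that $Dy$ is symmetric. Let $\phi_k$ be the Moreau envelope of the extended $\varphi_0$ with parameter $1/k$. It is convex on $\R^n$, its gradient is $k$-Lipschitz, and the graph of its gradient is $\{(x+y/k,y):(x,y)\in\Gamma\}$. Let $\varphi_0^k$ be the sum of $|x|^2/2k$ and a mollification of $\phi_k$ at scale $k^{-2}$. Then
\[
k^{-1}I\le D^2\varphi_0^k\le(k+1)I,
\]
and the graphs of $D\varphi_0^k$ converge to $\Gamma$. By Huang's theorem, their complete flows are graphs of gradients. By Theorem~\ref{t:main}, these flows converge locally smoothly to $M_t$. So $Dy$ is symmetric, and the induced metric $h=Dy$ is a complete Hessian metric on $\Omega$.

The flow equation reads $\p_ty=h^{ij}\p_i\p_jy=D\log\det h$, which implies \eqref{e:KRF}. Finally, $h(t)\to D^2\varphi_0$ in distributions by Step 2.
\end{proof}

\end{document}
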